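\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[round]{natbib}
\usepackage[hidelinks]{hyperref}

\newcommand{\ALC}{\mathcal{ALC}}
\newcommand{\ALCHI}{\mathcal{ALCHI}}
\newcommand{\four}{\mathbf{4}}
\newcommand{\ALCHIfour}{\mathcal{ALCHI}^{\four}_{\triangle}}
\newcommand{\Amc}{\mathcal{A}}
\newcommand{\Fmc}{\mathcal{F}}
\newcommand{\Imc}{\mathcal{I}}
\newcommand{\Tmc}{\mathcal{T}}
\newcommand{\Asf}{\mathsf{A}}
\newcommand{\Csf}{\mathsf{C}}
\newcommand{\Dsf}{\mathsf{D}}
\newcommand{\Rsf}{\mathsf{R}}
\newcommand{\Ssf}{\mathsf{S}}
\newcommand{\Usf}{\mathsf{U}}
\newcommand{\Wsf}{\mathsf{W}}
\newcommand{\Zsf}{\mathsf{Z}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\cl}{\mathsf{cl}}
\newcommand{\ctr}{\mathsf{ctr}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
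\newcommand{\bD}{\mathbb{D}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\bJ}{\mathbb{J}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\Eval}{\mathrm{Eval}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\PCSP}{\mathrm{PCSP}}
\newcommand{\sel}{\mathrm{sel}}
\newcommand{\ptime}{\mathbf{P}}
\newcommand{\np}{\mathbf{NP}}
\newcommand{\conp}{\mathbf{coNP}}
\newcommand{\bhtwo}{\mathbf{BH}_2}
\newcommand{\pone}{\mathbf{P}^{\mathbf{NP}[1]}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\title{Classifying Queries With Exact Truth Values\\ in Paraconsistent Description Logics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
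\maketitle

\begin{abstract}
We study conjunctive queries with Belnapian value operators over four-valued $\ALCHI$ knowledge bases. Their data complexity is known to be $\bhtwo$-complete in the worst case over all ontologies and queries. We refine this bound to a classification of every ontology--query pair: query answering is in $\ptime$, $\np$-complete, $\conp$-complete, or hard for both $\np$ and $\conp$, and an algorithm determines the case. The last case is governed by finitely many promise constraint satisfaction problems (PCSPs). Their tractability yields $\pone$-completeness, and their hardness yields $\bhtwo$-completeness. All five complexities occur for a single atomic query, and no algorithm separates the last two unless the polynomial hierarchy collapses. To prove this, we show that it is undecidable whether a finite-template PCSP is tractable or $\np$-hard, unless $\ptime=\np$.
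\end{abstract}

\section{Introduction}\label{sec:intro}

In ontology-mediated query answering (OMQA), a query is evaluated over data together with an ontology, usually written in a description logic (DL). The classical semantics stops giving useful answers as soon as the data contradict the ontology. Paraconsistent DLs avoid this by allowing an assertion to be exactly true ($\mathbf T$), exactly false ($\mathbf F$), both ($\mathbf B$) or neither ($\mathbf N$) \citep{Belnap,MMH}.

\citet{BBK} added operators for these four values to conjunctive queries. Their main result reduces the entailment of such a query to one classical entailment and one classical non-entailment. From it they derive the complexity of query answering in four-valued $\ALCHI$ and its sublogics. For $\ALC$ and its extensions, the data complexity is complete for the class $\bhtwo$, also called $\mathbf{DP}$. A later article extends the reduction and the complexity analysis to four-valued roles \citep{BBKj}.

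These are worst-case results. They exhibit one hard ontology and query, and leave open how hard any other pair is. In classical OMQA, this finer question has a complete answer: every union of conjunctive queries over an $\ALCHI$ ontology is in $\ptime$ or $\conp$-complete. This follows from a connection with constraint satisfaction problems (CSPs) \citep{BCLW,LW} and the CSP dichotomy theorem \citep{Bulatov,Zhuk}. Applying the classical dichotomy to the two halves of the reduction does not classify queries with values. The halves speak about the same data, and their conjunction can be much easier than either of them.

Our first contribution is a classification that covers every four-valued $\ALCHI$ ontology and every query with values. Query answering is in $\ptime$, $\np$-complete, $\conp$-complete, or hard for both $\np$ and $\conp$, and the case is decidable (Theorem~\ref{thm:main}). Queries in the last case need not be $\bhtwo$-complete: some are complete for $\pone$, polynomial time with one $\np$ query. We compute from the query finitely many promise CSPs whose complexity separates these two outcomes (Theorem~\ref{thm:fine}). The five complexities are therefore exhaustive if promise CSPs obey a $\ptime$ versus $\np$-hard dichotomy, which is an open problem. For the worst case over the rooted queries of a fixed ontology, we obtain exactly four complexities without that hypothesis (Corollary~\ref{cor:tbox}).

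One would like an effective criterion for the last boundary as well. Our second contribution is that none exists unless the polynomial hierarchy collapses, even for $\ALC$ and the fixed query $\mathbf T(\Asf(a))$ (Theorem~\ref{thm:undec}). The reason is a result of independent interest: unless $\ptime=\np$, tractability of finite-template promise CSPs is undecidable (Theorem~\ref{thm:pcsp}). The closest earlier result is due to \citet{Larrauri}, who used tilings to show that solvability by certain linear and integer relaxations is undecidable. Failure of those algorithms does not imply hardness. Our templates are $\np$-hard whenever the tiling does not exist.

Section~\ref{sec:prelim} recalls the logic and the queries, and Section~\ref{sec:csp} translates them to and from CSPs. The classification is proved in Section~\ref{sec:class} and the undecidability results in Section~\ref{sec:undec}. Section~\ref{sec:concl} discusses what remains open. The proof of one translation is in the appendix.

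\section{Four-Valued $\ALCHI$ and Queries With Values}\label{sec:prelim}

The definitions in this section are those of \citet{BBK}.

\subsubsection*{Syntax}
A role $\Ssf$ is a role name or the inverse of one. The concepts of $\ALCHIfour$ are formed from concept names, $\top$ and $\bot$ using $\neg$, $\triangle$, $\sqcap$, $\sqcup$, $\exists\Ssf$ and $\forall\Ssf$. A \emph{TBox} $\Tmc$ is a finite set of concept inclusions $\Csf\sqsubseteq\Dsf$ and role inclusions $\Ssf\sqsubseteq\Ssf'$. An \emph{ABox} $\Amc$ is a finite set of assertions $\Asf(a)$ and $\Rsf(a,b)$, where $\Asf$ is a concept name and $\Rsf$ a role name. An $\ALC$ TBox has no $\triangle$, inverses or role inclusions.

\subsubsection*{Semantics}
A \emph{$\four$-interpretation} $\Imc$ has a nonempty domain $\Delta$ and treats individual names and roles classically. It gives each concept name $\Asf$ a positive extension $\Asf^\pp\subseteq\Delta$ and a negative extension $\Asf^\nn\subseteq\Delta$. For complex concepts,
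\begin{align*}
\top^\pp&=\Delta, & \top^\nn&=\emptyset,\\
(\neg\Csf)^\pp&=\Csf^\nn, & (\neg\Csf)^\nn&=\Csf^\pp,\\
(\triangle\Csf)^\pp&=\Csf^\pp, & (\triangle\Csf)^\nn&=\Delta\setminus\Csf^\pp,\\
(\Csf\sqcap\Dsf)^\pp&=\Csf^\pp\cap\Dsf^\pp, & (\Csf\sqcap\Dsf)^\nn&=\Csf^\nn\cup\Dsf^\nn.
\end{align*}
An element is in $(\forall\Ssf.\Csf)^\pp$ if all its $\Ssf$-successors are in $\Csf^\pp$, and in $(\forall\Ssf.\Csf)^\nn$ if some $\Ssf$-successor is in $\Csf^\nn$. The constructors $\bot$, $\sqcup$ and $\exists$ are the De Morgan duals of $\top$, $\sqcap$ and $\forall$. A \emph{$\four$-model} of $\langle\Tmc,\Amc\rangle$ satisfies all inclusions and assertions when concepts are read through their positive extensions.

\subsubsection*{Queries}
A \emph{Boolean conjunctive query with values} (BCQV) is an existentially closed conjunction of atoms $\Rsf(t,t')$, $\Asf(t)$ and $\mathbf X(\Asf(t))$. Here $\mathbf X\in\{\mathbf T,\mathbf B,\mathbf N,\mathbf F\}$, and the terms are variables or individual names.

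\begin{definition}[Entailment]
A \emph{match} of $\q$ in $\Imc$ is a map $\pi$ from terms to $\Delta$ that agrees with $\Imc$ on individual names, satisfies the role atoms, and has
\begin{itemize}[noitemsep,topsep=2pt]
\item $\pi(t)\in\Asf^\pp$ for the atoms $\Asf(t)$, $\mathbf T(\Asf(t))$ and $\mathbf B(\Asf(t))$ of $\q$;
\item $\pi(t)\in\Asf^\nn$ for the atoms $\mathbf F(\Asf(t))$ and $\mathbf B(\Asf(t))$ of $\q$.
\end{itemize}
The match is \emph{exact} if, moreover, $\pi(t)\notin\Asf^\nn$ for the $\mathbf T$- and $\mathbf N$-atoms, and $\pi(t)\notin\Asf^\pp$ for the $\mathbf F$- and $\mathbf N$-atoms. We write $\langle\Tmc,\Amc\rangle\models_\four\q$ if every $\four$-model has a match and some $\four$-model has an exact match. The problem $\Eval(\Tmc,\q)$ asks, given an ABox $\Amc$, whether $\langle\Tmc,\Amc\rangle\models_\four\q$.
\end{definition}

Queries with answer variables need no separate treatment. Up to renaming individuals, such a query has finitely many Boolean instances, and checking a candidate answer is the disjoint union of the corresponding problems.

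\subsubsection*{Complexity Classes}
Hardness always refers to polynomial-time many-one reductions. The class $\bhtwo$ consists of the intersections of an $\np$ language with a $\conp$ language. It is complete for this class to decide, given formulas $(\varphi,\psi)$, whether $\varphi$ is satisfiable and $\psi$ is not. We have $\np\cup\conp\subseteq\pone\subseteq\bhtwo$. The disjoint union of SAT and its complement is $\pone$-complete, so a problem is $\pone$-hard iff it is both $\np$-hard and $\conp$-hard. If $\pone=\bhtwo$, then $\bhtwo$ is closed under complement and the polynomial hierarchy collapses \citep{Kadin}. We assume $\ptime\neq\np$ throughout, since otherwise all our problems are in $\ptime$.

The following result is the one we refine.

\begin{theorem}[{\citealp[Theorems 2 and 3]{BBK}}]\label{thm:bbk}
From an $\ALCHIfour$ TBox $\Tmc$ and a BCQV $\q$, one can compute a classical $\ALCHI$ TBox $\Tmc^\cl$, a Boolean conjunctive query $\q^+$, an ABox $\Amc_\q$ and a possibly empty disjunction of assertions $\q^\ctr$ such that, for every ABox $\Amc$,
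\[
\langle\Tmc,\Amc\rangle\models_\four\q
\quad\text{iff}\quad
\langle\Tmc^\cl,\Amc^\cl\rangle\models\q^+
\ \text{ and }\
\langle\Tmc^\cl,\Amc^\cl\cup\Amc_\q\rangle\not\models\q^\ctr .
\]
Here $\Amc^\cl$ renames each concept name $\Asf$ to $\Asf^+$, and the individual names introduced by the construction are fresh. Every problem $\Eval(\Tmc,\q)$ is in $\bhtwo$, and one of them is $\bhtwo$-hard.
\end{theorem}

\section{Queries and Constraint Satisfaction}\label{sec:csp}

\subsubsection*{Constraint Satisfaction Problems}
Structures are finite, nonempty and relational. We write $\bI\to\bB$ if there is a homomorphism from $\bI$ to $\bB$, and use $+$ for disjoint union and $\times$ for direct product. The problem $\CSP(\bB)$ is the class of all $\bI$ with $\bI\to\bB$. For a finite set $\fB$ of structures, $\CSP(\fB)$ is the union of their CSPs.

Every $\CSP(\bB)$ is in $\ptime$ or $\np$-complete \citep{Bulatov,Zhuk}, and we call $\bB$ \emph{easy} or \emph{hard} accordingly. This property is decidable: $\bB$ is easy iff there is a homomorphism $s\colon\bB^4\to\bB$ with $s(x,y,z,x)=s(y,x,y,z)$ for all $x,y,z$ \citep[see][]{BKW}. If $\bB$ is easy, a homomorphism to it can also be found in polynomial time when one exists \citep{BJK}.

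A \emph{template} is a pair $(\bC,\bB)$ with $\bC\to\bB$. The \emph{promise CSP} $\PCSP(\bC,\bB)$ requires us to accept when $\bI\to\bC$ and to reject when $\bI\not\to\bB$. Either answer is allowed on other inputs.

\subsubsection*{From Queries to Structures}
For finite sets $\fB,\fC$ of structures of one signature, let
\[
\Diff(\fB,\fC)=\CSP(\fB)\setminus\CSP(\fC).
\]

\begin{proposition}\label{prop:to}
From an $\ALCHIfour$ TBox $\Tmc$ and a BCQV $\q$, one can compute $\fB$ and $\fC$ such that $\Eval(\Tmc,\q)$ and $\Diff(\fB,\fC)$ are polynomial-time many-one equivalent.
\end{proposition}

Intuitively, $\fB$ describes the models with an exact match and $\fC$ the models with no match. The proof, given in the appendix, combines the translations of \citet{BCLW}, \citet{FV} and \citet{Kun}. The point that needs care is that both halves of Theorem~\ref{thm:bbk} must be translated by the same pair of reductions.

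\subsubsection*{From Structures to Queries}
For the converse, one atomic query suffices. The encoding of CSPs by covering axioms follows \citet{LW}. We keep the colours in negative extensions, where an ABox cannot assert them.

\begin{proposition}\label{prop:from}
Given structures $\bB\not\to\bC$, one can compute an $\ALC$ TBox $\Tmc$ such that $\Eval(\Tmc,\mathbf T(\Asf(a)))$ is polynomial-time many-one equivalent to $\Diff(\{\bB\},\{\bC\})$.
\end{proposition}

\begin{proof}
We use concept names $\Asf$, $\Zsf_b$ ($b\in\bB$) and $\Wsf_c$ ($c\in\bC$), a concept name $\Rsf$ for each relation symbol $R$, and role names $\Usf,\Ssf_1,\Ssf_2,\dots$. The TBox consists of $\top\sqsubseteq\bigsqcup_b\neg\Zsf_b$, $\top\sqsubseteq\bigsqcup_c\neg\Wsf_c$ and, for each $n$-ary symbol $R$,
\begin{align*}
\exists\Usf.(\Rsf\sqcap\exists\Ssf_1.\neg\Zsf_{b_1}\sqcap\dots\sqcap\exists\Ssf_n.\neg\Zsf_{b_n})&\sqsubseteq\neg\Asf &&\text{for }(b_1,\dots,b_n)\notin R^\bB,\\
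\exists\Usf.(\Rsf\sqcap\exists\Ssf_1.\neg\Wsf_{c_1}\sqcap\dots\sqcap\exists\Ssf_n.\neg\Wsf_{c_n})&\sqsubseteq\Asf &&\text{for }(c_1,\dots,c_n)\notin R^\bC.
\end{align*}
An ABox $\Amc$ defines a structure $\bI_\Amc$ on its individuals and $a$. The relation $R$ contains $(x_1,\dots,x_n)$ iff, for some $e$, the ABox contains $\Usf(a,e)$, $\Rsf(e)$ and all $\Ssf_i(e,x_i)$.

We claim that some $\four$-model has $a^\Imc\notin\Asf^\nn$ iff $\bI_\Amc\to\bB$. Given such a model, send each $x$ to some $b$ with $x^\Imc\in\Zsf_b^\nn$. The axioms make this map a homomorphism. Conversely, let $h\colon\bI_\Amc\to\bB$. Take the domain of $\bI_\Amc$ as $\Delta$, and read the roles and the positive extensions of all concept names except $\Asf$ from $\Amc$. Set $\Zsf_b^\nn=h^{-1}(b)$, $\Wsf_c^\nn=\Asf^\pp=\Delta$ and $\Asf^\nn=\Delta\setminus\{a\}$. This is a $\four$-model.

Symmetrically, some $\four$-model has $a^\Imc\notin\Asf^\pp$ iff $\Asf(a)\notin\Amc$ and $\bI_\Amc\to\bC$. Hence $\mathbf T(\Asf(a))$ is entailed iff $\bI_\Amc\to\bB$ and, in addition, $\Asf(a)\in\Amc$ or $\bI_\Amc\not\to\bC$.

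To reduce $\Eval$ to $\Diff$, map $\Amc$ to $\bI_\Amc+\bB$ if $\Asf(a)\in\Amc$, and to $\bI_\Amc$ otherwise. For the other reduction, use one individual $e$ per tuple of the input $\bI$. This gives an ABox without $\Asf(a)$ for which $\bI_\Amc$ equals $\bI$ up to isolated elements.
\end{proof}

\section{Complexity of Individual Queries}\label{sec:class}

We first remove redundant structures. Call $(\fB,\fC)$ \emph{reduced} if no member of $\fB$ maps to another member of $\fB$ or to a member of $\fC$. Deleting offending members of $\fB$ one at a time gives a reduced pair and does not change $\Diff(\fB,\fC)$. From now on, $(\fB,\fC)$ is reduced.

For $\bB\in\fB$, take the products $\bB\times\bC$ with $\bC\in\fC$ and delete, one at a time, those that map to another remaining product. Let $\fC_\bB$ be the resulting set. Then $\bB\notin\CSP(\fC_\bB)$, and
\begin{equation}\label{eq:rel}
\text{if }\bI\to\bB,\text{ then }\ \bI\in\CSP(\fC)\iff\bI\in\CSP(\fC_\bB).
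\end{equation}

The next definition measures how hard it is to test membership in $\CSP(\fC)$ once a homomorphism to $\bB$ is known. It is a form of the lifted languages of \citet{KRT}. The dichotomy in Lemma~\ref{lem:lift} is essentially the one for restricted CSPs proved by \citet{GM}.

\begin{definition}[Lifts]
Let $\bB\in\fB$ and $\bD=\bB\times\bC\in\fC_\bB$. The \emph{lift} $\bD/\bB$ has the domain of $\bD$. For each symbol $R$ and tuple $\bar b\in R^\bB$, it has a relation $R_{\bar b}$ consisting of the tuples of $R^\bD$ that project to $\bar b$. We call $(\bB,\bD)$ a \emph{hard pair} if $\bD/\bB$ is hard, and an \emph{easy pair} otherwise.
\end{definition}

\begin{lemma}\label{lem:lift}
For an easy pair $(\bB,\bD)$, one can decide in polynomial time whether $\bI\to\bD$, given $\bI$ and a homomorphism $h\colon\bI\to\bB$. For a hard pair, there is a polynomial-time map $\psi\mapsto\bJ_\psi$ on formulas such that
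\begin{itemize}[noitemsep,topsep=2pt]
\item $\bJ_\psi\to\bB$ for every $\psi$;
\item $\bJ_\psi\to\bD$ if $\psi$ is satisfiable, and $\bJ_\psi\notin\CSP(\fC)$ if it is not.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\bI_h$ be obtained by placing each $\bar x\in R^\bI$ in $R_{h(\bar x)}$. A homomorphism $\bI_h\to\bD/\bB$ is also a homomorphism $\bI\to\bD$. Conversely, if $\bI\to\bD$, there is some $g\colon\bI\to\bC$, and $(h,g)$ maps $\bI_h$ to $\bD/\bB$. This proves the first claim.

For the second, apply a reduction from SAT to $\CSP(\bD/\bB)$. In its output, an occurrence in position $i$ of $R_{\bar b}$ assigns the sort $b_i$ to an element. If some element receives two sorts, the output is a no-instance, and we put $\bI=\bB$. Otherwise the output has the form $\bI_h$ for some $h\colon\bI\to\bB$. In both cases $\bI\to\bB$, and $\bI\to\bD$ iff $\psi$ is satisfiable.

Let $\bJ_\psi=\bI+\bD$. As $\bD$ maps to no other member of $\fC_\bB$, \eqref{eq:rel} shows that $\bJ_\psi\in\CSP(\fC)$ iff $\bI\to\bD$.
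\end{proof}

\begin{table}[t]
\centering
\begin{tabular}{lcc}
\toprule
 & No hard pair & Some hard pair\\
\midrule
Every $\bB\in\fB$ is easy & in $\ptime$ & $\conp$-complete\\
Some $\bB\in\fB$ is hard & $\np$-complete & $\pone$-hard and in $\bhtwo$\\
\bottomrule
\end{tabular}
\caption{Complexity of $\Diff(\fB,\fC)$ for a reduced pair $(\fB,\fC)$.}\label{tab:main}
\end{table}

Our main classification follows.

\begin{theorem}\label{thm:main}
The complexity of $\Diff(\fB,\fC)$ is as given in Table~\ref{tab:main}. Consequently, for every $\ALCHIfour$ TBox $\Tmc$ and BCQV $\q$, the problem $\Eval(\Tmc,\q)$ is in $\ptime$, $\np$-complete, $\conp$-complete, or both $\np$-hard and $\conp$-hard. The case can be computed from $\Tmc$ and $\q$.
\end{theorem}

\begin{proof}
Membership in $\bhtwo$ is immediate. If every $\bB\in\fB$ is easy, then $\CSP(\fB)\in\ptime$, so the difference is in $\conp$.

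Suppose there is no hard pair. Guess $\bB\in\fB$ and $h\colon\bI\to\bB$, and use Lemma~\ref{lem:lift} to check that $\bI$ maps to no member of $\fC_\bB$. By \eqref{eq:rel}, this is an $\np$ algorithm for the difference. If all members of $\fB$ are also easy, then $\bB$ and $h$ can be found in polynomial time, and any choice gives the right answer.

Now let $\bB\in\fB$ be hard. Since the pair $(\fB,\fC)$ is reduced, $\bI+\bB$ maps neither to a member of $\fC$ nor to a member of $\fB$ other than $\bB$. So $\bI+\bB\in\Diff(\fB,\fC)$ iff $\bI\to\bB$, which proves $\np$-hardness. If there is a hard pair, then $\bJ_\psi\in\Diff(\fB,\fC)$ iff $\psi$ is unsatisfiable, which proves $\conp$-hardness.

The claims about queries follow from Proposition~\ref{prop:to}. Reducing the pair, forming the lifts and testing them for hardness are all effective.
\end{proof}

In the last case of the table, two $\np$ queries always suffice. One query is enough if we can tell in advance which of the two tests matters, and telling this is a promise problem. For a hard pair $(\bB,\bD)$, define the nonempty set of templates
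\[
\mathcal P(\bB,\bD)=\{(\bD,\bB')\mid\bB'\in\fB,\ \bD\to\bB'\}.
\]

\begin{theorem}\label{thm:fine}
Suppose that $(\fB,\fC)$ falls in the last case of Table~\ref{tab:main}.
\begin{enumerate}[noitemsep,topsep=2pt]
\item If, for every hard pair, some template in $\mathcal P(\bB,\bD)$ has its PCSP in $\ptime$, then $\Diff(\fB,\fC)$ is $\pone$-complete.
\item If, for some hard pair, all templates in $\mathcal P(\bB,\bD)$ have $\np$-hard PCSPs, then $\Diff(\fB,\fC)$ is $\bhtwo$-complete.
\end{enumerate}
In particular, if every finite-template PCSP is in $\ptime$ or $\np$-hard, then every $\Eval(\Tmc,\q)$ is in $\ptime$ or complete for one of $\np$, $\conp$, $\pone$ and $\bhtwo$.
\end{theorem}

\begin{proof}
For item 1, run one polynomial-time PCSP algorithm per hard pair on the input $\bI$. If one of them accepts, then $\bI\in\CSP(\fB)$. We ask the oracle whether $\bI\in\CSP(\fC)$ and negate the answer. If all of them reject, then $\bI\not\to\bD$ for every hard pair $(\bB,\bD)$. By \eqref{eq:rel}, $\bI$ is then a yes-instance iff there are $\bB\in\fB$ and $h\colon\bI\to\bB$ such that $\bI\not\to\bD$ for every easy pair $(\bB,\bD)$. By Lemma~\ref{lem:lift}, this is one $\np$ query. Hardness follows from Theorem~\ref{thm:main}.

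For item 2, fix the hard pair. Given a formula $\varphi$, let $\bI_\varphi$ be the disjoint union of $\bD$ and the outputs on $\varphi$ of reductions from SAT to all the PCSPs in $\mathcal P(\bB,\bD)$. If $\varphi$ is satisfiable, then $\bI_\varphi\to\bD$. If it is not, then $\bI_\varphi$ maps to no $\bB'\in\fB$: when $\bD\to\bB'$ the corresponding reduction excludes it, and otherwise the summand $\bD$ does.

Consider $\bI_\varphi+\bJ_\psi$. If $\varphi$ is unsatisfiable, it is outside $\CSP(\fB)$. If both formulas are satisfiable, it maps to $\bD$ and so lies in $\CSP(\fC)$. If $\varphi$ is satisfiable and $\psi$ is not, it maps to $\bB$ and is outside $\CSP(\fC)$. This proves $\bhtwo$-hardness.
\end{proof}

By Proposition~\ref{prop:from}, the next two examples realise all five complexities with the query $\mathbf T(\Asf(a))$ and $\ALC$ TBoxes.

\begin{example}
Let $\bK_n$ be the complete graph on $n$ vertices and $\mathbb L$ a single loop. Then $\Diff(\{\bB\},\{\bC\})$ is in $\ptime$ for $(\bB,\bC)=(\mathbb L,\bK_2)$, $\np$-complete for $(\bK_3,\bK_2)$ and $\conp$-complete for $(\mathbb L,\bK_3)$. For $(\bK_4,\bK_3)$ it is exact four-colourability, which is $\bhtwo$-complete \citep{Rothe}.
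\end{example}

\begin{example}\label{ex:nae}
Let $\bC_1$ and $\bB_1$ have domain $\{0,1\}$ and one ternary relation $R$. In $\bC_1$ it contains the triples with exactly one $1$, and in $\bB_1$ the non-constant triples. We have $\bC_1\to\bB_1$ and $\bB_1\not\to\bC_1$. Both structures are hard \citep{Schaefer}, while $\PCSP(\bC_1,\bB_1)\in\ptime$ \citep{BG}.

The pair $(\bB_1,\bB_1\times\bC_1)$ is hard. Indeed, take an instance of $\CSP(\bC_1)$ and replace each occurrence of a variable $x$ by a new variable $x'$. Add the constraints $R(x,u,v)$ and $R(x',u,v)$ with new $u,v$. Over $\bC_1$ they just say $x=x'$, so the answer is preserved. The new instance has an explicit homomorphism to $\bB_1$: put $u=0$ and $v=1$ everywhere, and give the values $0,0,1$ to the three copies in each original constraint. The lift is therefore hard.

Since $\bB_1\times\bC_1$ is homomorphically equivalent to $\bC_1$, Theorem~\ref{thm:fine} shows that $\Diff(\{\bB_1\},\{\bC_1\})$ is $\pone$-complete.
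\end{example}

\subsubsection*{Classifying Ontologies}
Call a BCQV \emph{rooted} if every variable is connected to an individual name by role atoms. If we fix only the TBox and take the worst case over rooted queries, promise problems play no role.

\begin{corollary}\label{cor:tbox}
For every $\ALCHIfour$ TBox $\Tmc$, either all the problems $\Eval(\Tmc,\q)$ with $\q$ rooted are in $\ptime$, or there is a class among $\np$, $\conp$ and $\bhtwo$ that contains all of them and for which one of them is complete.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, it suffices to treat the case where some rooted $\q_1$ is $\np$-hard and some rooted $\q_2$ is $\conp$-hard. Rename them so that they share no terms. Let $\Amc_1,\Amc_2$ be ABoxes such that no individual name of $\Amc_1$ or $\q_1$ occurs in $\Amc_2$ or $\q_2$. We show that $\langle\Tmc,\Amc_1\cup\Amc_2\rangle\models_\four\q_1\wedge\q_2$ iff $\langle\Tmc,\Amc_i\rangle\models_\four\q_i$ for both $i$. This makes $\q_1\wedge\q_2$ $\bhtwo$-hard.

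The disjoint union of $\four$-models of $\langle\Tmc,\Amc_1\rangle$ and $\langle\Tmc,\Amc_2\rangle$ is a $\four$-model of $\langle\Tmc,\Amc_1\cup\Amc_2\rangle$. If both queries are entailed, every $\four$-model of the latter has matches of both, and a disjoint union provides an exact match. Conversely, let $\q_1\wedge\q_2$ be entailed. Its exact match gives a $\four$-model of each $\langle\Tmc,\Amc_i\rangle$ with an exact match of $\q_i$. If some $\four$-model of $\langle\Tmc,\Amc_i\rangle$ had no match of $\q_i$, then neither would its disjoint union with a model of the other ABox, because $\q_i$ is rooted. This would contradict the entailment.
\end{proof}

\section{Undecidability of the Full Classification}\label{sec:undec}

We first show that the promise problems in Theorem~\ref{thm:fine} can be arbitrary.

\begin{proposition}\label{prop:embed}
From a template $(\bC,\bB)$, one can compute an $\ALC$ TBox $\Tmc$ such that $\Eval(\Tmc,\mathbf T(\Asf(a)))$ is $\pone$-complete if $\PCSP(\bC,\bB)\in\ptime$, and $\bhtwo$-complete if $\PCSP(\bC,\bB)$ is $\np$-hard.
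\end{proposition}

\begin{proof}
Take $\bC_1,\bB_1$ from Example~\ref{ex:nae}, with a new relation symbol. Let $\bC'$ have as its domain the product of the domains of $\bC$ and $\bC_1$. Its old relations constrain the first coordinates as in $\bC$, and its new relation constrains the second coordinates as in $\bC_1$. Define $\bB'$ from $\bB$ and $\bB_1$ in the same way. An input maps to $\bC'$ iff its two reducts map to $\bC$ and $\bC_1$, and similarly for $\bB'$.

Hence $\bC'\to\bB'$ and $\bB'\not\to\bC'$. Inputs that use only the new symbol show, as in Example~\ref{ex:nae}, that $\bB'$ and the pair $(\bB',\bB'\times\bC')$ are hard. Moreover, $\PCSP(\bB'\times\bC',\bB')=\PCSP(\bC',\bB')$ inherits both tractability and $\np$-hardness from $\PCSP(\bC,\bB)$. Now apply Theorem~\ref{thm:fine} and Proposition~\ref{prop:from}.
\end{proof}

A \emph{tiling system} $\Theta$ consists of a finite set $\Gamma$, a tile $\gamma_0\in\Gamma$ and relations $H,V\subseteq\Gamma^2$. A \emph{tiling} of the quadrant $\{0,1,\dots\}^2$, or of a square $\{0,\dots,N-1\}^2$, is a map $t$ to $\Gamma$ with $t(0,0)=\gamma_0$, $(t(i,j),t(i+1,j))\in H$ and $(t(i,j),t(i,j+1))\in V$ wherever these are defined. It is undecidable whether $\Theta$ tiles the quadrant \citep[see][]{BGG}. If it does not, then by K\H{o}nig's lemma it fails to tile some square.

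\begin{theorem}\label{thm:pcsp}
From a tiling system $\Theta$, one can compute a template $(\bC_\Theta,\bB_\Theta)$ whose PCSP is in $\ptime$ if $\Theta$ tiles the quadrant, and $\np$-hard otherwise. In particular, unless $\ptime=\np$, it is undecidable whether a finite-template PCSP is in $\ptime$.
\end{theorem}

The idea of placing a grid inside the solutions of a relaxation comes from \citet{Larrauri}. We design the template so that the grid is present in every polymorphism that has no heavy coordinate. A polymorphism will record the orders of magnitude of something like a probability measure, with a tile for each pair of magnitudes. Repeatedly passing to the heavier half of a set either reaches a heavy point or visits enough magnitudes to tile a large square. A related alternative between influential coordinates and threshold minors is used for ordered Boolean PCSPs by \citet{BGS}.

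\begin{definition}[Scales]
A \emph{scale} on a finite nonempty set $E$ consists of binary relations $\succeq$ and $\rhd$ on the subsets of $E$ and a map $\theta$ from pairs of subsets to $\Gamma$. Writing $S\approx T$ for $S\succeq T\succeq S$, we require the following for all subsets.
\begin{enumerate}[label=(S\arabic*),noitemsep,topsep=2pt,leftmargin=3em]
\item $\succeq$ is total and transitive, and $S\supseteq T$ implies $S\succeq T$.
\item If $S$ is the disjoint union of $T_1$ and $T_2$, then $T_i\succeq S$ or $S\rhd T_i$ for some $i$.
\item If $S\rhd T$ and $U_1,U_2\succeq T$ are disjoint, then $U_1\cup U_2\succeq S$.
\item There are no disjoint $U_1,U_2\succeq E$.
\item $\theta(E,E)=\gamma_0$. If $S\approx T$, then $\theta(S,U)=\theta(T,U)$ and $\theta(U,S)=\theta(U,T)$. If $S\rhd T$, then $(\theta(S,U),\theta(T,U))\in H$ and $(\theta(U,S),\theta(U,T))\in V$.
\end{enumerate}
\end{definition}

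We view a scale as a single map $s$ from pairs of subsets to $B=\{0,1\}\times\{0,1\}\times\Gamma$. For any such map $s$ and any $\pi\colon E\to E'$, the \emph{minor} $s^\pi$ is given by $s^\pi(S,T)=s(\pi^{-1}S,\pi^{-1}T)$. Preimages preserve the Boolean operations, so minors of scales are scales.

Let $E_0=\{0,1\}^4$. Conversely, $s$ is a scale if all its minors on $E_0$ are. To see this, note that each instance of an axiom concerns at most four sets, their Boolean combinations and $E$. Let $\pi\colon E\to E_0$ record membership in these sets. They are then unions of fibres of $\pi$, so the instance for $s$ follows from the instance for $s^\pi$ and their images.

\subsubsection*{The Template}
The structure $\bC_\Theta$ has domain $\{0,1\}^2$, and $\bB_\Theta$ has domain $B$. There is one relation $R$, whose positions are indexed by the pairs $(S,T)$ of subsets of $E_0$. In $\bC_\Theta$, it contains for each $e\in E_0$ the tuple $(S,T)\mapsto([e\in S],[e\in T])$, where brackets denote truth values. In $\bB_\Theta$, it contains the scales on $E_0$. Both structures are computable from $\Theta$.

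An element of the power $\bC_\Theta^E$ is a pair of subsets of $E$. The tuples of $R$ in this power are the maps $(S,T)\mapsto(\pi^{-1}S,\pi^{-1}T)$ with $\pi\colon E\to E_0$. By the preceding paragraph,
\begin{equation}\label{eq:pol}
\text{the homomorphisms }\bC_\Theta^E\to\bB_\Theta\text{ are exactly the scales on }E.
\end{equation}

\begin{lemma}\label{lem:easy}
We always have $\bC_\Theta\to\bB_\Theta$. If $\Theta$ tiles the quadrant, then $\PCSP(\bC_\Theta,\bB_\Theta)\in\ptime$.
\end{lemma}

\begin{proof}
Let $t$ be a tiling. For $p\in[0,1]$, let $\lambda(p)=m$ if $2^{-m-1}<p\le2^{-m}$, and let $\lambda(0)=\infty$. Define $\kappa\colon[0,1]^2\to B$ by
\[
\kappa(p,p')=\bigl([\lambda(p)\le\lambda(p')],\ [\lambda(p')=\lambda(p)+1<\infty],\ t(\lambda(p),\lambda(p'))\bigr),
\]
where an argument $\infty$ of $t$ is read as $0$.

For every probability measure $\mu$ on $E_0$, the map $(S,T)\mapsto\kappa(\mu(S),\mu(T))$ is a scale. Axioms (S1) and (S5) are immediate. For (S2), the heavier part has measure at least $\mu(S)/2$, so its $\lambda$-value equals that of $S$ or exceeds it by one. For (S3), if $\lambda(\mu(S))=m$, then both $U_i$ have measure above $2^{-m-2}$, and their union has measure above $2^{-m-1}$. For (S4), $U\succeq E_0$ means $\mu(U)>1/2$.

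For point masses, this argument uses only the tile $t(0,0)=\gamma_0$. So the restriction of $\kappa$ to $\{0,1\}^2$ is defined, and is a homomorphism $\bC_\Theta\to\bB_\Theta$, whether or not a tiling exists.

Given an input $\bI$, consider the following linear program. Each element $v$ has unknowns $p_v,p'_v\in[0,1]$. Each tuple of $R^\bI$ has an unknown probability measure $\mu$ on $E_0$, subject to $(\mu(S),\mu(T))=(p_v,p'_v)$ whenever $v$ is its entry in position $(S,T)$. If $\bI\to\bC_\Theta$, point masses give a solution. Any solution gives the homomorphism $v\mapsto\kappa(p_v,p'_v)$ to $\bB_\Theta$. Testing feasibility therefore solves the PCSP in polynomial time.
\end{proof}

\begin{lemma}\label{lem:select}
Suppose that $\Theta$ does not tile the $N\times N$ square, and let $K=2^N$. Then each scale $s$ on a set $E$ can be assigned a nonempty set $\sel(s)\subseteq E$ of size less than $K$, such that $\pi(\sel(s))\subseteq\sel(s^\pi)$ for every $\pi\colon E\to E'$.
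\end{lemma}

\begin{proof}
Let $c_s(S)$ be the supremum of the lengths of sequences of pairwise disjoint sets $U_1,\dots,U_n\succeq S$. The empty set may be repeated, so the value may be infinite. Define
\[
\sel(s)=\{e\in E\mid c_s(\{e\})<K\}.
\]

\emph{Nonemptiness.} Start with $E$. While the current set has at least two elements, split it into two nonempty parts and pass to a part given by (S2). We obtain a chain from $E$ to a singleton $\{e\}$. Each step from $S$ to $T$ has $S\approx T$ or, failing that, $S\rhd T$. Let $d$ be the number of steps of the second kind. They cut the chain into blocks numbered $0,\dots,d$, each consisting of $\approx$-equivalent sets. By (S5), the tile $\theta(S,U)$ for $S$ in block $i$ and $U$ in block $j$ depends only on $(i,j)$, and these tiles form a tiling of the $(d+1)\times(d+1)$ square. Hence $d+1<N$.

By (S4), $c_s(E)\le1$. If $S\approx T$, then $c_s(T)=c_s(S)$. If $S\rhd T$, grouping disjoint sets in pairs and applying (S3) gives $c_s(T)\le2c_s(S)+1$. Thus $c_s(\{e\})\le2^{d+1}-1<K$, and $e\in\sel(s)$.

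\emph{Size.} By (S1), some $e\in\sel(s)$ satisfies $\{e'\}\succeq\{e\}$ for all $e'\in\sel(s)$. Then $|\sel(s)|\le c_s(\{e\})<K$.

\emph{Minors.} Suppose that $U_1,\dots,U_n$ are pairwise disjoint and $U_i\succeq\{\pi(e)\}$ in $s^\pi$. Their preimages are pairwise disjoint, and in $s$ we have $\pi^{-1}U_i\succeq\pi^{-1}\{\pi(e)\}\succeq\{e\}$. So $c_{s^\pi}(\{\pi(e)\})\le c_s(\{e\})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pcsp}]
By Lemma~\ref{lem:easy}, it remains to prove hardness when $\Theta$ does not tile the quadrant. Take $K$ and $\sel$ from Lemma~\ref{lem:select}. We use the standard long-code reduction \citep{AGH,BBKO}.

A label cover instance over $E$ is a nonempty list of constraints $\pi(u)=v$, where $u,v$ are distinct variables and $\pi\colon E\to E$. For every $\varepsilon>0$, there is a finite set $E$ for which it is $\np$-hard to distinguish satisfiable instances from those in which every assignment satisfies less than an $\varepsilon$ fraction of the constraints \citep{ALMSS,Raz}. Choose $\varepsilon=1/K$.

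Given an instance, take a copy of $\bC_\Theta^E$ for each variable. For each constraint $\pi(u)=v$ and all $S,T\subseteq E$, identify $(S,T)$ in the copy of $v$ with $(\pi^{-1}S,\pi^{-1}T)$ in the copy of $u$. Call the result $\bI$. A satisfying assignment $\ell$ gives a homomorphism $\bI\to\bC_\Theta$, which projects the copy of $u$ to the coordinate $\ell(u)$.

Conversely, by \eqref{eq:pol}, a homomorphism $\bI\to\bB_\Theta$ gives scales $s_u$ with $s_v=s_u^\pi$ for every constraint $\pi(u)=v$. Choose the value of each $u$ uniformly and independently from $\sel(s_u)$. Since $\pi(\sel(s_u))\subseteq\sel(s_v)$, each constraint holds with probability at least $1/K$. Some assignment therefore satisfies at least a $1/K$ fraction of the constraints.
\end{proof}

\begin{theorem}\label{thm:undec}
Unless the polynomial hierarchy collapses, it is undecidable whether $\Eval(\Tmc,\mathbf T(\Asf(a)))$ is $\bhtwo$-complete for a given $\ALC$ TBox $\Tmc$. This holds even if the problem is known to be either $\pone$-complete or $\bhtwo$-complete.
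\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:embed} to $(\bC_\Theta,\bB_\Theta)$. The resulting problem is $\pone$-complete if $\Theta$ tiles the quadrant, and $\bhtwo$-complete otherwise. It can be both only if $\pone=\bhtwo$.
\end{proof}

\section{Conclusion and Discussion}\label{sec:concl}

We have refined the worst-case $\bhtwo$ bound for queries with values into a classification of individual queries. If $\np\neq\conp$, the four cases of Theorem~\ref{thm:main} are mutually exclusive, so one can decide whether a query is in $\ptime$, in $\np$ or in $\conp$. In contrast, one cannot decide whether it attains the worst case, unless the polynomial hierarchy collapses. The classification uses only the shape of the reduction in Theorem~\ref{thm:bbk}. It thus applies to any variant of the semantics that reduces in the same way to one entailment and one non-entailment of unions of conjunctive queries in $\ALCHI$.

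We have not proved that the five complexities are exhaustive. By Theorem~\ref{thm:fine}, a query of any other complexity would lie between $\pone$ and $\bhtwo$, and would yield a finite-template PCSP that is neither in $\ptime$ nor $\np$-hard. Whether such a PCSP exists is open. Theorem~\ref{thm:pcsp} shows that a dichotomy for PCSPs, if true, cannot have a decidable criterion as the one for CSPs does. We also leave open the exact cost of computing the case in Theorem~\ref{thm:main}, and whether Corollary~\ref{cor:tbox} extends to queries that are not rooted.

\appendix
\section{Proofs of Section~\ref{sec:csp}}

We prove Proposition~\ref{prop:to}. Let $\Omega$ be a finite set of colours and $\Fmc$ a finite set of $\Omega$-coloured structures, called \emph{patterns}. A colouring of $\bI$ is \emph{$\Fmc$-free} if no pattern has a colour-preserving homomorphism into it. The structures that admit an $\Fmc$-free colouring form a \emph{pattern class}. Such classes are the usual normal form for the logic MMSNP of \citet{FV}. They are closed under homomorphic preimages.

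The \emph{incidence multigraph} of a structure joins each fact to the element in each of its positions. A structure is a \emph{tree} if this multigraph is connected and acyclic. It has \emph{girth above $m$} if no cycle passes through $m$ or fewer facts. We use two published results.

\begin{theorem}[\citealp{BCLW}]\label{thm:bclw}
Given a classical $\ALCHI$ TBox $\Tmc$, a Boolean union of conjunctive queries $\mathbf p$ without individual names, and a finite set $\sigma$ of concept and role names, one can compute a pattern class that contains a nonempty $\sigma$-ABox $\Amc$ iff $\langle\Tmc,\Amc\rangle\not\models\mathbf p$.
\end{theorem}

\begin{theorem}[{\citealp[Theorem 1]{Kun}}]\label{thm:kun}
For every finite signature and all $m,n$, there is a polynomial-time map $\bJ\mapsto\bJ'$ such that $\bJ'$ has girth above $m$, and $\bJ\to\bD$ iff $\bJ'\to\bD$ for every $\bD$ with fewer than $n$ elements.
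\end{theorem}

The first step removes the individual names of the query.

\begin{lemma}\label{lem:names}
From $\Tmc$ and $\q$, one can compute finite unions $X$ and $Y$ of pattern classes, over a common signature $\tau$, such that $\Eval(\Tmc,\q)$ is polynomial-time many-one equivalent to $X\setminus Y$.
\end{lemma}

\begin{proof}
Concept and role names that occur in neither $\Tmc$ nor $\q$ can be given full extensions in any $\four$-model. We may therefore delete all assertions that use them.

Let $N$ be the set of individual names of $\q$. The signature $\tau$ has a symbol for each remaining concept or role name and each way of filling some, none or all of its positions with names from $N$. The arity is the number of unfilled positions, or one if all are filled. We regard the elements of a $\tau$-structure $\bI$ as new individual names. Then $\bI$ describes an ABox $\Amc_\bI$, obtained by writing the filled-in names back and dropping the argument of each fully filled symbol. Every ABox has such a description, computable in polynomial time.

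Let $X$ and $Y$ consist of the structures $\bI$ for which, respectively,
\[
\langle\Tmc^\cl,\Amc_\bI^\cl\cup\Amc_\q\rangle\not\models\q^\ctr
\qquad\text{and}\qquad
\langle\Tmc^\cl,\Amc_\bI^\cl\rangle\not\models\q^+.
\]
The equivalence follows from Theorem~\ref{thm:bbk}. Both conditions have the form $\langle\Tmc^\cl,\Amc_\bI^\cl\cup\Amc_0\rangle\not\models\mathbf p$ with fixed $\Amc_0$ and $\mathbf p$. We show that such a condition defines a finite union of pattern classes.

If $\mathbf p$ is the empty disjunction, replace it by $\exists x\,\mathsf M(x)$ with $\mathsf M$ fresh. Let $N_0$ consist of $N$, the individual names in $\Amc_0$ and $\mathbf p$, and one fresh name. For each $c\in N_0$, add $\mathsf O_c(c)$ to $\Amc_0$, where $\mathsf O_c$ is fresh. In each disjunct of $\mathbf p$, replace $c$ by a quantified variable $x_c$ and add the atom $\mathsf O_c(x_c)$. The condition is unchanged, because $\mathsf O_c$ can be interpreted as a singleton. By Theorem~\ref{thm:bclw}, it now says that $\Amc_\bI^\cl\cup\Amc_0$ has an $\Fmc$-free colouring, for a computable $\Fmc$. Isolated elements do not affect this, so we take the domain to be that of $\bI$ together with $N_0$.

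Fix a colouring $\chi_0$ of $N_0$. For each $P\in\Fmc$ and each colour-preserving partial map $\rho$ from $P$ to $N_0$, apply $\rho$ to the facts of $P$ and delete those that land in $\Amc_0$. Discard $(P,\rho)$ if a remaining fact has no description in $\tau$. Otherwise form a $\tau$-structure on the elements outside the domain of $\rho$ by describing each remaining fact, with a new element for each fully filled symbol. Colour the new elements in all possible ways.

A colouring $\chi$ of $\bI$ combines with $\chi_0$ into an $\Fmc$-free colouring iff none of the resulting coloured structures maps to $(\bI,\chi)$. If one of them is empty, then $\chi_0$ is impossible. Otherwise they define a pattern class. Taking the union over $\chi_0$ finishes the proof.
\end{proof}

The second step is the construction of \citet{FV}, carried out for several classes at once. \citet{BBN} prove a corresponding statement for promise problems.

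\begin{lemma}\label{lem:fv}
From finite unions $X,Y$ of pattern classes over $\tau$, one can compute finite sets of structures $\fB,\fC$ and polynomial-time maps $f,g$ such that
\begin{align*}
\bI\in X&\iff f(\bI)\in\CSP(\fB), & \bJ\in\CSP(\fB)&\iff g(\bJ)\in X,\\
\bI\in Y&\iff f(\bI)\in\CSP(\fC), & \bJ\in\CSP(\fC)&\iff g(\bJ)\in Y.
\end{align*}
\end{lemma}

\begin{proof}
A coloured structure avoids a pattern iff it avoids one of its connected components. By taking a union over the choices of components, we may assume that all patterns are connected. Let $k,m\ge1$ bound the numbers of elements and facts of all patterns involved in $X$ and $Y$.

The new signature has an $n$-ary symbol $R_F$ for each $\tau$-structure $F$ with domain $\{1,\dots,n\}$, where $n\le k$. The structure $f(\bI)$ has the domain of $\bI$, and $R_F$ contains $(a_1,\dots,a_n)$ iff $i\mapsto a_i$ is a homomorphism $F\to\bI$. For $\bJ$ over the new signature, let $\bJ^\flat$ be the $\tau$-structure on the same domain in which each fact $R_F(a_1,\dots,a_n)$ is replaced by the image of $F$ under $i\mapsto a_i$. The identity is a homomorphism $\bJ\to f(\bJ^\flat)$.

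Fix one of the pattern classes, say $Z$, given by $\Omega$ and $\Fmc$. A \emph{rooted pattern} is a connected $\Omega$-coloured $\tau$-structure with at most $k$ elements and a distinguished root, taken up to isomorphism. A \emph{type} is a pair $(\omega,\Sigma)$ of a colour and a set of rooted patterns with root colour $\omega$. We require that $\Sigma$ contains the one-element pattern without facts, and contains no rooted version of a member of $\Fmc$.

Let $\bD_Z$ be the structure whose elements are the types and whose relations are as follows. Given $F$ and types $(\omega_i,\Sigma_i)$ for $i\le n$, form a coloured structure $G$ from $F$ by giving $i$ the colour $\omega_i$ and attaching at $i$, by its root, a copy of every member of $\Sigma_i$. The tuple of types is in $R_F$ iff, for each $i$, every rooted pattern that maps to $G$ with its root at $i$ belongs to $\Sigma_i$. We prove three claims.

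\emph{(a) If $\bI\in Z$, then $f(\bI)\to\bD_Z$.} Fix an $\Fmc$-free colouring. Send each element $a$ to its colour and the set of rooted patterns that map to $\bI$ with their root at $a$. This is a type. For a fact $R_F(a_1,\dots,a_n)$ of $f(\bI)$, the corresponding $G$ maps to the coloured $\bI$ with $i\mapsto a_i$. The condition defining $R_F$ follows.

\emph{(b) If $f(\bI)\to\bD_Z$, then $\bI\in Z$.} Colour each element by the colour of its type. Suppose that some $P\in\Fmc$, with domain $\{1,\dots,n\}$, maps to $\bI$ by $i\mapsto a_i$. Let $F$ be $P$ without colours. Then $R_F(a_1,\dots,a_n)$ holds in $f(\bI)$, and $P$ maps identically into the corresponding $G$. So the type of $a_1$ contains $P$ rooted at $1$, a contradiction.

\emph{(c) If $\bJ$ has girth above $m$ and $\bJ\to\bD_Z$, then $\bJ^\flat\in Z$.} Write $(\omega_a,\Sigma_a)$ for the type of $a$, and give $a$ the colour $\omega_a$. We show that for every tree $T\subseteq\bJ$ and $a\in T$, each rooted pattern that maps to $T^\flat$ with its root at $a$ belongs to $\Sigma_a$. We use induction on the number of facts of $T$. If there are none, the pattern is a single element without facts, which is in $\Sigma_a$.

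Otherwise, choose a fact $R_F(a_1,\dots,a_n)$ of $T$ with $a=a_j$. Removing it leaves disjoint trees $T_1,\dots,T_n$ with $a_i\in T_i$. Let $Q$ be the image of the pattern. It is connected, contains $a$ and has at most $k$ elements. If $Q$ meets $T_i$, then its part $Q_i$ in $T_i^\flat$ contains $a_i$ and is connected, since $a_i$ separates $T_i$ from the rest of $T$. By induction, $Q_i$ rooted at $a_i$ belongs to $\Sigma_{a_i}$. All other facts of $Q$ lie in the copy of $F$. Hence $Q$ maps to the corresponding $G$ with $a\mapsto j$, and the original pattern belongs to $\Sigma_a$. This completes the induction.

If a member of $\Fmc$ mapped to $\bJ^\flat$, it would map to $T^\flat$ for a connected $T\subseteq\bJ$ with at most $m$ facts. Such a $T$ is a tree, so some $\Sigma_a$ would contain a rooted member of $\Fmc$. This is impossible, and (c) follows.

By (a) and (b), $\bI\in Z$ iff $f(\bI)\to\bD_Z$. If $\bJ^\flat\in Z$, then $\bJ\to f(\bJ^\flat)\to\bD_Z$. Together with (c), this shows that $\bJ\to\bD_Z$ iff $\bJ^\flat\in Z$ whenever $\bJ$ has girth above $m$.

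Let $\fB$ and $\fC$ collect the structures $\bD_Z$ for the classes that make up $X$ and $Y$, respectively. A class with no types is empty by (a) and is omitted. Finally, let $g(\bJ)=(\bJ')^\flat$, where $\bJ'$ is given by Theorem~\ref{thm:kun} for a size bound exceeding that of every $\bD_Z$. The same $f$ and $g$ serve all the classes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:to}]
By Lemma~\ref{lem:names}, $\Eval(\Tmc,\q)$ is equivalent to $X\setminus Y$. The maps $f$ and $g$ of Lemma~\ref{lem:fv} are reductions in both directions between $X\setminus Y$ and $\Diff(\fB,\fC)$.
\end{proof}

\end{document}
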